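\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{exam}{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Aut}{\operatorname{Aut}}
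\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bs}{\overline{\sigma}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Fullness of crossed products by non-amenable groups]{Fullness of crossed products of factors\\ by non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marrakchi determined when the crossed product $N=M\rtimes_\sigma\Gamma$ of a factor by an amenable group is a full factor. We treat arbitrary discrete groups. We characterize the fullness of $N$ by a non-amenability property of the action of $\Gamma$ on $M'\cap N^\omega$. For full $M$, we also give a necessary condition involving only the map $\bs:\Gamma\to\Out(M)$. It implies that Marrakchi's sufficient condition for fullness is necessary for all linear groups, and for all groups with bounded finite subgroups when the closure of $\bs(\Gamma)$ is locally compact or non-archimedean. In particular, the factor of a torsion-free inner amenable ICC group has property Gamma. Finally, we show that in general $\bs$ does not determine whether $N$ is full.
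\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}
A factor is \emph{full} \cite{Co74} when all its bounded centralizing nets are asymptotically scalar. For a $\II_1$ factor, this means that property Gamma fails. Consider an action $\sigma:\Gamma\curvearrowright M$ of a discrete group on a factor, and suppose that $N=M\rtimes_\sigma\Gamma$ is a factor. We are interested in what the fullness of $N$ imposes on $\sigma$. All factors in this paper are $\sigma$-finite, and they may be of any type.

Let $\bs:\Gamma\to\Out(M)$ be the induced homomorphism. We say that $\bs$ is \emph{proper} on a subgroup if its restriction to that subgroup has finite kernel and discrete image. The group $\Gamma$ acts by conjugation on $\partial\Gamma=\beta\Gamma\setminus\Gamma$ and on the closed subset
\[
\partial_\sigma\Gamma=\{x\in\partial\Gamma \mid \lim_{g\to x}\bs(g)=1\}.
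\]
Building on work of Jones \cite{Jo81} and Choda \cite{Ch81}, Marrakchi proved the following two results \cite[Theorems A and B]{Ma18a}.
\begin{itemize}
\item[(M1)] If $\Gamma$ is amenable, then $N$ is full if and only if $M$ is full and $\bs$ is proper on $\Gamma$.
\item[(M2)] If $M$ is full and $\partial_\sigma\Gamma$ carries no invariant probability measure, then $N$ is full.
\end{itemize}
Bannon, Marrakchi and Ozawa \cite{BMO19} then proved an analogue of the necessity part of (M1) for co-amenable inclusions with expectation. For $M\subset N$, their hypothesis again requires $\Gamma$ to be amenable. Marrakchi and Vaes \cite{MV22} extended the sufficiency part to outer actions of locally compact groups. These results give no necessary condition for fullness when $\Gamma$ is not amenable, and they do not say whether (M2) has a converse.

Our first theorem is a characterization with no assumption on $\Gamma$. For an ultrafilter $\omega$, the algebra $M'\cap N^\omega$ has a canonical faithful normal state, which is preserved by $\Gamma$. Let $\pi_\omega$ be the resulting unitary representation of $\Gamma$ on the $(M'\cap N)$-module
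\[
\cH_\omega=\rL^2(M'\cap N^\omega)\ominus \rL^2(M'\cap N).
\]
Following Bekka \cite{Be90}, a representation $\pi$ on $\cH$ is called \emph{amenable} if $\B(\cH)$ has an $\Ad\pi(\Gamma)$-invariant state.

\begin{letterthm}\label{thmA}
Let $\sigma:\Gamma\curvearrowright M$ be an action of any discrete group on a factor, such that $N=M\rtimes_\sigma\Gamma$ is a factor. The following are equivalent:
\begin{itemize}
\item[$(\rm i)$] $N$ is full.
\item[$(\rm ii)$] For every $\omega$, there is no $\Ad\pi_\omega(\Gamma)$-invariant state on $\B(\cH_\omega)$ which is normal on $M'\cap N$.
\end{itemize}
If these conditions hold, then the representation of $\Gamma$ on $\rL^2(M'\cap M^\omega)\ominus\C$ is non-amenable for every $\omega$.
\end{letterthm}

When $\ker\bs$ is finite, $M'\cap N$ is finite dimensional and $(\rm ii)$ just says that $\pi_\omega$ is non-amenable. A priori, fullness only excludes \emph{invariant vectors} in $\cH_\omega$.

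For full $M$, we obtain an obstruction which can be read from $\bs$. Call a probability measure on $\partial\Gamma$ \emph{tame} if the corresponding state on $C(\partial\Gamma)$ extends to a $\Gamma$-invariant state on $\ell^\infty(\partial\Gamma)$. This notion depends only on $\Gamma$, and tame measures are invariant. Informally, an invariant measure comes from F\o lner sets for conjugation which go to infinity, and it is tame if their size stays bounded for each fixed degree of invariance.

\begin{letterthm}\label{thmB}
Let $\sigma:\Gamma\curvearrowright M$ be an action of any discrete group on a full factor. If $M\rtimes_\sigma\Gamma$ is a full factor, then $\partial_\sigma\Gamma$ carries no tame probability measure.
\end{letterthm}

These two theorems contain the necessity part of (M1). Indeed, let $\Gamma$ be amenable and $N$ full. Every nonzero representation of $\Gamma$ is amenable, so $M$ is full by Theorem \ref{thmA}. Every nonempty $\Gamma$-set has an invariant mean, so $\partial_\sigma\Gamma=\emptyset$ by Theorem \ref{thmB}, which means that $\bs$ is proper. This argument does not need the non-strong ergodicity theorem of \cite{PSV18}, on which \cite{Ma18a} relies.

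Theorem \ref{thmB} gives the converse of (M2) for two large classes of groups. We say that $\Gamma$ has \emph{bounded finite subgroups} if the orders of its finite subgroups are bounded, as is the case for virtually torsion-free groups. A topological group is \emph{non-archimedean} if its open subgroups form a basis at $1$. For a linear group $\Gamma$, we denote by $\cI(\Gamma)$ its \emph{inner radical} in the sense of Tucker-Drob \cite{TD14}. It is the largest normal subgroup $A$ such that $\Gamma/C_\Gamma(A)$ is amenable.

\begin{letterthm}\label{thmC}
Let $\sigma:\Gamma\curvearrowright M$ be an action of a countable group on a full factor, such that $N=M\rtimes_\sigma\Gamma$ is a factor. Assume one of the following:
\begin{itemize}
\item[$(\rm a)$] $\Gamma$ is linear over a field.
\item[$(\rm b)$] $\Gamma$ has bounded finite subgroups, and the closure of $\bs(\Gamma)$ in $\Out(M)$ is locally compact or non-archimedean.
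\end{itemize}
Then $N$ is full if and only if $\partial_\sigma\Gamma$ carries no invariant probability measure. In case $(\rm a)$, this holds if and only if $\bs$ is proper on $\cI(\Gamma)$.
\end{letterthm}

\begin{exam}
Let $\pi$ be a faithful orthogonal representation of a countable linear group $G$ on a separable space $H_\R$ of dimension at least $2$. The free Bogoljubov action of $G$ is outer \cite[Corollary B]{MV22}. By \cite[Theorem A]{H14} and (M1), it is proper on the amenable group $\cI(G)$ exactly when $\pi(\cI(G))$ is discrete. Hence $\Gamma(H_\R)''\rtimes_\pi G$ is full if and only if $\pi(\cI(G))$ is discrete in $\cO(H_\R)$.
\end{exam}

Case (b) is of interest even for $M=\C$. Effros \cite{Ef73} showed that an ICC group is inner amenable whenever its factor has property Gamma, and he asked about the converse. Vaes \cite{Va09} found a counterexample, and a finitely generated one is given in \cite{FG26}. By Theorem \ref{thmC}, every counterexample has arbitrarily large finite subgroups.

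\begin{lettercor}\label{corD}
Let $\Gamma$ be a countable ICC group with bounded finite subgroups, for instance a torsion-free one. Then $L(\Gamma)$ has property Gamma if and only if $\Gamma$ is inner amenable.
\end{lettercor}

One would like a criterion in terms of $\bs$ which, like (M1), is necessary and sufficient, and which holds for all groups. Our last theorem shows that there is none.

\begin{letterthm}\label{thmE}
There exist a countable torsion-free group $\Gamma$, a full $\II_1$ factor $M$ with separable predual and two outer actions $\sigma,\sigma':\Gamma\curvearrowright M$ inducing the same homomorphism $\Gamma\to\Out(M)$, such that $M\rtimes_{\sigma'}\Gamma$ is full and $M\rtimes_\sigma\Gamma$ is not.
\end{letterthm}

In this example, $\partial_\sigma\Gamma=\partial_{\sigma'}\Gamma$ carries an invariant measure by (M2), and it carries no tame measure by Theorem \ref{thmB}. So neither of these two results has a converse in general. The topological assumption in Theorem \ref{thmC}(b) therefore cannot be dropped, and Vaes's group shows that the assumption on finite subgroups cannot be dropped either. We do not obtain a group theoretic criterion for groups with unbounded finite subgroups, even when $M=\C$.

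As in \cite{BMO19}, we detect fullness through the compact operators in the $C^*$-algebra generated by the left and right actions of $N$. Almost central vectors alone do not contradict fullness, because the limit state may be singular on $N$. The main point in Theorems \ref{thmA} and \ref{thmB} is to make this state normal, which we do with products of two independent copies of the given nets. In Theorem \ref{thmA}, these products realize Bekka's representation $\pi\otimes\overline{\pi}$; see \cite[Section 9]{IM19} for a related stable spectral gap property of full $\II_1$ factors.

\tableofcontents

\section{Preliminaries}

\subsection*{Crossed products and standard form}
Let $N=M\rtimes_\sigma\Gamma$ with $M$ a factor. We denote by $u_g$ the canonical unitaries and by $\rE_M:N\to M$ the canonical expectation. Fix a faithful normal state $\varphi=\varphi\circ\rE_M$ on $N$, and put $\xi=\varphi^{1/2}\in\rL^2(M)\subset\rL^2(N)$. We write $\lambda(a)\rho(b)\eta=a\eta b$ for $a,b\in N$ and $\eta\in\rL^2(N)$.

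The group $\cG=\{cu_g\mid c\in\cU(M),\ g\in\Gamma\}$ spans a dense $*$-subalgebra of $N$. For $w=cu_g\in\cG$, put $\deg w=g$ and $\theta_w=\Ad(w)|_M$. We have an orthogonal decomposition
\begin{equation}\label{grading}
\rL^2(N)=\bigoplus_{g\in\Gamma}\rL^2(M)u_g .
\end{equation}
Both $w\xi$ and $\xi w$ lie in the summand indexed by $\deg w$, and $w\xi w^*=\theta_w(\xi)$.

Let $Q=M'\cap N$ and $K=\ker\bs$. Each term in the Fourier expansion of an element of $Q$ is a scalar multiple of some $w\in\cG$ with $\theta_w=\id$. Hence $Q\subset M\rtimes K$, and $Q$ lies in the centralizer of $\varphi$. Put $\tau=\varphi|_Q=\rE_M|_Q$. This is a $\Gamma$-invariant trace, and $\varphi(cq)=\varphi(c)\tau(q)$ for $c\in M$ and $q\in Q$. If $N$ is a factor, then $\Gamma$ acts ergodically on $Q$, so $\tau$ is the only invariant normal state on $Q$.

\subsection*{Ultrapowers}
For a cofinal ultrafilter $\omega$ on a directed set, $N^\omega$ is the Ocneanu ultrapower, for which we refer to \cite{AH12}. The weak limit along $\omega$ is a faithful normal conditional expectation $\rE:N^\omega\to N$. It maps $M'\cap N^\omega$ onto $Q$, and $\psi=\tau\circ\rE$ is the canonical state on $M'\cap N^\omega$. It is invariant under $\alpha_g=\Ad(u_g)$.

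\subsection*{Full factors}
We give $\cU(M)$ the strong topology and $\Aut(M)$ the $u$-topology. The action of $\Aut(M)$ on $\cU(M)$ is jointly continuous. We use three facts.
\begin{itemize}
\item[(F1)] If $M$ is full, then $\Ad:\cU(M)\to\Inn(M)$ is open and $\Out(M)$ is Hausdorff (\cite{Co74}, see also \cite[Section 2]{Ma18a}).
\item[(F2)] A factor $N$ is full if and only if $N'\cap N^\omega=\C$ for all $\omega$ (\cite[Theorem 5.2]{AH12}, \cite[Corollary 3.7]{HMV16}).
\item[(F3)] If $N$ is a full factor, then $C^*(\lambda(N),\rho(N))$ contains the compact operators (\cite[Theorem 2.1]{Co75}, \cite[Theorem A]{Ma18b}).
\end{itemize}
Let $e_\xi$ be the projection onto $\C\xi$. We will apply (F3) in the following form.

\begin{lem}\label{criterion}
Suppose that $N$ is a factor and that there is a state $\Psi$ on $\B(\rL^2(N))$ such that $\Psi(e_\xi)=0$, $\Psi\circ\lambda\leq2\varphi$ and
\[
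\Psi(\lambda(w)\rho(b))=\langle w\xi b,\xi\rangle\quad\text{for all } w\in\cG,\ b\in N.
\]
Then $N$ is not full.
\end{lem}
\begin{proof}
By the Cauchy--Schwarz inequality, $|\Psi(\rho(b)\lambda(a))|\leq\sqrt2\,\|b\|\,\|a\xi\|$ for all $a,b\in N$. So the displayed identity extends from the span of $\cG$ to all of $N$. Thus $\Psi$ agrees with the vector state of $\xi$ on $C^*(\lambda(N),\rho(N))$. These two states differ at $e_\xi$, so $N$ is not full by (F3).
\end{proof}

\subsection*{Means and ultrafilters}
A \emph{mean} on a set $X$ is a state on $\ell^\infty(X)$. We view $\partial\Gamma$ as the set of nonprincipal ultrafilters on $\Gamma$. For $U\subset\Gamma$, let $\partial U\subset\partial\Gamma$ be the clopen set of those which contain $U$. Then
\[
\partial_\sigma\Gamma=\bigcap_{V}\partial\big(\bs^{-1}(V)\big),
\]
where $V$ runs over the neighborhoods of $1$ in $\Out(M)$. When $M$ is full, compactness shows that $\bs$ is proper on a subgroup $A$ if and only if $\partial A\cap\partial_\sigma\Gamma=\emptyset$.

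Measures on $\partial\Gamma$ are always Radon measures. An invariant probability measure $\mu$ on $\partial_\sigma\Gamma$ gives a conjugation invariant mean $m(U)=\mu(\partial U)$ on $\Gamma$, which vanishes on finite sets and gives mass $1$ to each $\bs^{-1}(V)$. The space $\partial_\sigma\Gamma$ carries a tame measure if and only if there is an invariant mean \emph{on the set $\partial\Gamma$} giving mass $1$ to each $\partial(\bs^{-1}(V))$.

\section{Proof of Theorem \ref{thmA}}

Fix $\omega$, and write $\cH=\cH_\omega$ and $\pi=\pi_\omega$. Put $P=M'\cap N^\omega$ and $P^\circ=P\cap\ker\rE$. Then $\cH$ is the closure of $P^\circ$ in $\rL^2(P,\psi)$. Since $Q$ lies in the centralizer of $\psi$, the $Q$-bimodule structure of $\cH$ is given by left and right multiplication on $P^\circ$. The bimodule $\cH\otimes_Q\cH$ is the separated completion of the algebraic tensor product $P^\circ\odot P^\circ$ for
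\[
\langle x\otimes y,x'\otimes y'\rangle=\psi\big(y'^*\rE(x'^*x)y\big).
\]
The group $\Gamma$ acts unitarily on it by $g\cdot(x\otimes y)=\alpha_g(x)\otimes\alpha_g(y)$. For $\zeta\in\cH\otimes_Q\cH$, define $d_\zeta,d'_\zeta\in\rL^1(Q,\tau)_+$ by
\[
\langle q\zeta,\zeta\rangle=\tau(d_\zeta q),\qquad\langle\zeta q,\zeta\rangle=\tau(d'_\zeta q)\qquad(q\in Q).
\]

\begin{lem}\label{vectors}
Suppose that $N$ is a factor and that $\B(\cH)$ has an $\Ad\pi(\Gamma)$-invariant state which is normal on $Q$. Then there is a net $(\zeta_n)$ in $P^\circ\odot P^\circ$ such that $d_{\zeta_n}\leq2$, $d'_{\zeta_n}\leq2$, $\|d'_{\zeta_n}-1\|_1\to0$ and $\|g\cdot\zeta_n-\zeta_n\|\to0$ for all $g\in\Gamma$.
\end{lem}
\begin{proof}
Let $B\subset\B(\cH)$ be the commutant of the right action of $Q$. It contains the left action of $Q$ and is normalized by $\pi(\Gamma)$. The given state restricts to an invariant normal state on $Q$, hence to $\tau$. Day's convexity argument gives normal states $\phi_n$ on $B$ such that $\|\phi_n\circ\Ad\pi(g)-\phi_n\|\to0$ for all $g$, and $\|\phi_n|_Q-\tau\|\to0$.

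We have the canonical identification $\rL^2(B)=\cH\otimes_Q\overline{\cH}$, under which $\Ad\pi(g)$ is implemented by $\pi(g)\otimes\overline{\pi(g)}$. The modular conjugation of $(P,\psi)$ preserves $\cH$ and commutes with $\pi$. It therefore identifies $\overline{\cH}$ with $\cH$, both as a $Q$-bimodule and as a representation. By the Powers--St\o rmer inequality, the unit vectors $\eta_n=\phi_n^{1/2}\in\cH\otimes_Q\cH$ are almost invariant. Moreover, $d_{\eta_n}\to1$ and $d'_{\eta_n}\to1$ in $\rL^1(Q)$. These properties survive perturbations whose norms tend to $0$, so we may assume that $\eta_n\in P^\circ\odot P^\circ$.

Put $p_n=1_{[0,2]}(d_{\eta_n})$, $p'_n=1_{[0,2]}(d'_{\eta_n})$ and $\zeta_n=p_n\eta_np'_n$. We have
\[
\|(1-p_n)\eta_n\|^2=\tau(d_{\eta_n}(1-p_n))\leq2\|d_{\eta_n}-1\|_1\to0,
\]
and likewise on the right. Hence $\|\zeta_n-\eta_n\|\to0$. Finally, $\|q\zeta_n\|^2\leq\|qp_n\eta_n\|^2\leq2\tau(q^*q)$ for $q\in Q$. This gives $d_{\zeta_n}\leq2$, and $d'_{\zeta_n}\leq2$ follows in the same way.
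\end{proof}

For $\zeta=\sum_r x_r\otimes y_r\in P^\circ\odot P^\circ$, define a normal completely positive $M$-bimodular map $\Phi_\zeta:N\to N$ by
\[
\Phi_\zeta(a)=\sum_{r,s}\rE\big(y_r^*\,\rE(x_r^*ax_s)\,y_s\big).
\]

\begin{lem}\label{maps}
Let $\zeta\in P^\circ\odot P^\circ$ satisfy $d_\zeta\leq 2$ and $d'_\zeta\leq2$.
\begin{itemize}
\item[$(\rm i)$] There is a positive functional $\Psi_\zeta$ on $\B(\rL^2(N))$ such that $\Psi_\zeta(e_\xi)=0$ and $\Psi_\zeta(\lambda(a)\rho(b))=\langle\Phi_\zeta(a)\xi b,\xi\rangle$ for all $a,b\in N$.
\item[$(\rm ii)$] For $w\in\cG$ of degree $g$, we have $\Phi_\zeta(w)=q_gw$, where $q_g\in Q$, $\|q_g\|\leq2$ and $\|q_g-d'_\zeta\|_1\leq\|\zeta\|\,\|g\cdot\zeta-\zeta\|$.
\item[$(\rm iii)$] $\varphi\circ\Phi_\zeta\leq2\varphi$.
\end{itemize}
\end{lem}
\begin{proof}
$(\rm i)$. Write $x_r=(x_{r,i})^\omega$ and $y_r=(y_{r,j})^\omega$. Put $z_{ij}=\sum_rx_{r,i}y_{r,j}$ and
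\[
\Psi_\zeta(T)=\lim_{j\to\omega}\lim_{i\to\omega}\langle Tz_{ij}\xi,z_{ij}\xi\rangle .
\]
For fixed $j$, we have $z_{ij}\to0$ weakly as $i\to\omega$, so $\Psi_\zeta(e_\xi)=0$. The iterated weak limit of $z_{ij}^*az_{ij}$ is $\Phi_\zeta(a)$, which gives the formula.

$(\rm ii)$. Since $wx=\alpha_g(x)w$ for $x\in P$, we get $\Phi_\zeta(w)=q_gw$ with
\[
q_g=\sum_{r,s}\rE\big(y_r^*\,\rE(x_r^*\alpha_g(x_s))\,\alpha_g(y_s)\big)\in Q .
\]
Thus $\tau(q_gq)=\langle(g\cdot\zeta)q,\zeta\rangle$ for all $q\in Q$. This gives the $\rL^1$-estimate and shows that $\Phi_\zeta(1)=d'_\zeta$. Hence $\|q_g\|\leq\|\Phi_\zeta\|\leq2$.

$(\rm iii)$. We claim that $\varphi(\Phi_\zeta(a))=\varphi(d_\zeta a)$ for all $a\in N$. By normality, we may take $a=w\in\cG$. If $\deg w\notin K$, both sides vanish, by $(\rm ii)$ and because $Q\subset M\rtimes K$. If $\deg w\in K$, then $w=cq$ with $c\in M$ and $q\in Q$. Since $\Phi_\zeta(q)\in Q$, we obtain
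\[
\varphi(\Phi_\zeta(w))=\varphi(c)\,\tau(\Phi_\zeta(q))=\varphi(c)\langle q\zeta,\zeta\rangle=\varphi(d_\zeta w).
\]
The claim implies $(\rm iii)$, because $d_\zeta\leq2$ and $d_\zeta$ lies in the centralizer of $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
$(\rm i)\Rightarrow(\rm ii)$. Suppose that $(\rm ii)$ fails for some $\omega$, and take $(\zeta_n)$ as in Lemma \ref{vectors}. By Lemma \ref{maps}$(\rm ii)$, we have $\Phi_{\zeta_n}(w)\to w$ strongly for every $w\in\cG$. By the two other parts of that lemma, any weak$^*$ accumulation point of $(\Psi_{\zeta_n})$ satisfies the assumptions of Lemma \ref{criterion}. So $N$ is not full.

$(\rm ii)\Rightarrow(\rm i)$. If $N$ is not full, then (F2) gives $\omega$ and a non-scalar $x\in N'\cap N^\omega$. Since $\rE(x)$ is a scalar, $x-\rE(x)$ is a nonzero invariant vector in $\cH_\omega$. Its normalized vector state violates $(\rm ii)$.

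For the last assertion, note that $\rE$ is scalar valued on $M'\cap M^\omega$. Hence $\cH_0=\rL^2(M'\cap M^\omega)\ominus\C$ is an invariant subspace of $\cH_\omega$. Since $Q$ commutes with $M^\omega$, we have $\psi(y^*qx)=\tau(q)\psi(y^*x)$ for $q\in Q$ and $x,y\in M'\cap M^\omega$. So the compression of $q$ to $\cH_0$ is the scalar $\tau(q)$. An invariant state on $\B(\cH_0)$, composed with this compression, would violate $(\rm ii)$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

When $\bs(g)$ is close to $1$, we can lift $g$ to some $w\in\cG$ with $\theta_w$ close to $\id$. Such lifts are only approximately equivariant up to scalars. The next lemma makes these scalars cancel in products of the form $w_iw_j^*$; compare the treatment of $\Gamma=\Z$ in \cite{Jo81}.

\begin{lem}\label{phases}
Let $M$ be full and let $\cO$ be a neighborhood of $1$ in $\cU(M)$. There is a neighborhood $\cW$ of $\id$ in $\Aut(M)$ with the following property. Let $\omega$ be an ultrafilter on a set $I$, and let $(t_i)_{i\in I}$ be elements of $\cG$ of the same degree, with $\theta_{t_i}\in\cW$. Then there is $J\in\omega$ such that $\theta(t_it_j^*)\in\cO$ for all $i,j\in J$ and $\theta\in\cW$.
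\end{lem}
\begin{proof}
Choose a symmetric neighborhood $\cO_1$ of $1$ and a neighborhood $\cW$ of $\id$ such that $\theta(\cO_1^3)\subset\cO$ for all $\theta\in\cW$. By (F1), we may shrink $\cW$ so that $\cW\cW^{-1}\cap\Inn(M)\subset\Ad(\cO_1)$. Fix $i_0\in I$. Then $t_it_{i_0}^*=z_ic_i$ with $z_i\in\T$ and $c_i\in\cO_1$. Since $z_i$ converges along $\omega$, there is $J\in\omega$ such that $z_i\overline{z_j}\in\cO_1$ for $i,j\in J$. For these indices, $t_it_j^*=z_i\overline{z_j}c_ic_j^*\in\cO_1^3$.
\end{proof}

We denote by $\Gamma^\omega$ the group of all families $(g_i)_{i\in I}$ in $\Gamma$, modulo equality $\omega$-almost everywhere. It contains $\Gamma$ as the constant families, and $\Gamma$ acts on $\Gamma^\omega/\Gamma$ by left translation.

\begin{lem}\label{folner}
Let $U\subset\Gamma$ and suppose that $\partial U$ carries a tame probability measure. Let $T\subset\Gamma$ be finite and $\delta>0$. Then there are an ultrafilter $\omega$ and a finitely supported probability measure $\nu$ on $\Gamma^\omega/\Gamma$ such that $\|h\nu-\nu\|_1\leq\delta$ for all $h\in T$, and such that each coset in the support of $\nu$ is different from $\Gamma$ and contains a family with all its entries in $U$.
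\end{lem}
\begin{proof}
Some invariant mean on the set $\partial\Gamma$ gives mass $1$ to $\partial U$. By Day's argument, there is a finitely supported probability measure $\nu_0$ on $\partial U$ with $\sum_{h\in T}\|h\nu_0-\nu_0\|_1\leq\delta$. This sum is additive over the orbits. After restricting and normalizing, we may thus assume that $\nu_0$ is supported on a single orbit $\Gamma\cdot\omega$, where $\omega$ is a nonprincipal ultrafilter on $I=\Gamma$.

If a permutation of $I$ fixes $\omega$, then it fixes $\omega$-almost every point. This classical fact holds because the remaining points split into three sets, each disjoint from its image. Consequently,
\[
\Gamma\cdot\omega\to\Gamma^\omega\setminus\Gamma:\quad k\cdot\omega\mapsto(kik^{-1})_{i\in I}
\]
is well defined and equivariant for conjugation. If $k\cdot\omega\in\partial U$, then $kik^{-1}\in U$ for $\omega$-almost every $i$. The quotient map $\Gamma^\omega\to\Gamma^\omega/\Gamma$ turns conjugation by $\Gamma$ into left translation. We take for $\nu$ the image of $\nu_0$ under the composition of these two maps.
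\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $N$ is a factor and that $\partial_\sigma\Gamma$ carries a tame measure. Fix a finite set $S\subset\cG$ and $\eps>0$. We will construct a state $\Psi$ on $\B(\rL^2(N))$ such that $\Psi(e_\xi)=0$ and
\begin{equation}\label{goal}
|\Psi(\lambda(a))-\varphi(a)|\leq2\eps\|a\|,\qquad
|\Psi(\lambda(s)\rho(b))-\langle s\xi b,\xi\rangle|\leq3\eps\|b\|
\end{equation}
for all $a,b\in N$ and $s\in S$. Lemma \ref{criterion}, applied to an accumulation point of these states as $S$ increases and $\eps\to0$, then shows that $N$ is not full.

\emph{Step 1: construction.} Let $\cW$ be given by Lemma \ref{phases} for
\[
\cO=\{c\in\cU(M)\mid\|(c-1)s\xi\|<\eps\text{ for all }s\in S\}.
\]
Choose a neighborhood $\cV\subset\cW$ of $\id$ such that $\cV^{-1}\theta_s\cV\theta_s^{-1}\subset\cW$ for all $s\in S$, and $\|\theta(\xi)-\xi\|\leq\eps$ for all $\theta\in\cV\cV^{-1}$. The set $U=\{\deg w\mid w\in\cG,\ \theta_w\in\cV\}$ is the preimage under $\bs$ of a neighborhood of $1$, so $\partial_\sigma\Gamma\subset\partial U$.

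Apply Lemma \ref{folner} with $T=\deg S$ and $\delta=\eps^2$, and let $F$ be the support of $\nu$. For each $x\in F$, choose a family $g_x=(g_{x,i})_i$ in the coset $x$, and $w_{x,i}\in\cG$ with $\deg w_{x,i}=g_{x,i}$ and $\theta_{w_{x,i}}\in\cV$. Define the following elements of $N$, which depend on $(i,j)\in I\times I$:
\[
W_x=w_{x,i}w_{x,j}^*,\qquad y=\sum_{x\in F}\nu(x)^{1/2}\,W_x .
\]
From now on, limits and the words ``almost everywhere'' refer to the ultrafilter on $I\times I$ given by $\lim_{i\to\omega}\lim_{j\to\omega}$. Put $\Psi=\lim\langle\,\cdot\,y\xi,y\xi\rangle$.

\emph{Step 2: orthogonality.} Let $x\neq x'$ in $F$. We claim that the degrees of $W_x$, $W_x^*W_{x'}$ and $W_xW_{x'}^*$ tend to infinity in $\Gamma$. Otherwise, one of them is almost everywhere equal to a constant $k$. In the three cases, this reads
\[
g_{x,i}=kg_{x,j},\qquad g_{x,i}^{-1}g_{x',i}=g_{x,j}^{-1}kg_{x',j},\qquad g_{x,i}^{-1}kg_{x',i}=g_{x,j}^{-1}g_{x',j}.
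\]
If a function of $i$ equals a function of $j$ almost everywhere, then both are $\omega$-almost everywhere constant. So $g_x\in\Gamma$ or $g_x^{-1}g_{x'}\in\Gamma$. Both are excluded, and the claim is proved.

In particular, the $W_x$ have pairwise distinct nontrivial degrees almost everywhere. By \eqref{grading}, we then have $\|y\xi\|=\|\xi y\|=1$ and $y\xi\perp\xi$. Thus $\Psi$ is a state and $\Psi(e_\xi)=0$. Since $F$ is a fixed finite set, the claim also gives
\begin{equation}\label{weak}
y^*y\xi\to\xi\quad\text{and}\quad\xi yy^*\to\xi\quad\text{weakly.}
\end{equation}

\emph{Step 3: the first estimate.} We have $\theta_{W_x}\in\cV\cV^{-1}$. Hence, almost everywhere,
\[
\|y\xi-\xi y\|^2=\sum_{x\in F}\nu(x)\|W_x\xi-\xi W_x\|^2\leq\eps^2 .
\]
By \eqref{weak}, $\langle a\xi y,\xi y\rangle=\langle a\xi,\xi yy^*\rangle\to\varphi(a)$. The first inequality in \eqref{goal} follows.

\emph{Step 4: the second estimate.} Let $s\in S$, $h=\deg s$ and $x\in F\cap h^{-1}F$. Put
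\[
t_i=w_{hx,i}^*\,s\,w_{x,i}\,s^* .
\]
Then $\theta_{t_i}\in\cW$. Since $g_{hx}^{-1}hg_x\in\Gamma$, the degree of $t_i$ is constant on a set belonging to $\omega$. By Lemma \ref{phases}, we have almost everywhere
\[
sW_xs^*=w_{hx,i}\,t_it_j^*\,w_{hx,j}^*=W_{hx}\,c,\quad\text{where } c=\theta_{w_{hx,j}}(t_it_j^*)\in\cO .
\]
Thus $sW_x\xi$ and $W_{hx}s\xi$ lie in the same summand of \eqref{grading}, at distance at most $\eps$ from each other. Put $\eta=\sum_{x\in F\cap h^{-1}F}\nu(x)^{1/2}W_{hx}s\xi$. By orthogonality,
\begin{align*}
\|sy\xi-\eta\|^2&\leq\eps^2+\nu(F\setminus h^{-1}F)\leq2\eps^2,\\
\|\eta-ys\xi\|^2&=\sum_{x\in F}\big|(h\nu)(x)^{1/2}-\nu(x)^{1/2}\big|^2\leq\eps^2 .
\end{align*}
Hence $\|sy\xi-ys\xi\|\leq3\eps$ almost everywhere. By \eqref{weak}, we have $\langle ys\xi b,y\xi\rangle=\langle s\xi b,y^*y\xi\rangle\to\langle s\xi b,\xi\rangle$. This proves the second inequality in \eqref{goal}.
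\end{proof}

\section{Proof of Theorem \ref{thmC}}

We need the following part of Tucker-Drob's structure theorem.

\begin{thm}[{\cite[Theorem 13]{TD14}}]\label{linear}
Let $G$ be a countable linear group. Then $\cI(G)$ is an amenable normal subgroup, $G/C_G(\cI(G))$ is amenable, and every conjugation invariant mean on $G$ gives mass $1$ to $\cI(G)$.
\end{thm}

For case (b), we look at the subgroup generated by a random tuple. An alternative between infinite subgroups and large finite subgroups of inner amenable groups already appears in \cite[Theorem 9]{TD14}. Let $X_k\subset\Gamma^k$ be the set of tuples $\mathbf g$ which generate an infinite subgroup $\langle\mathbf g\rangle$. The group $\Gamma$ acts on $X_k$ by simultaneous conjugation.

\begin{lem}\label{tuples}
Let $M$ be full. There is an equivariant map $\kappa:X_k\to\partial\Gamma$ such that $\kappa(\mathbf g)\in\partial\langle\mathbf g\rangle$ for all $\mathbf g$, and $\kappa(\mathbf g)\in\partial_\sigma\Gamma$ whenever $\bs$ is not proper on $\langle\mathbf g\rangle$.
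\end{lem}
\begin{proof}
Choose such a point for one tuple $\mathbf g$ in each orbit. The stabilizer of $\mathbf g$ centralizes $\langle\mathbf g\rangle$, so it fixes the chosen point. Hence the choice extends equivariantly, and both requirements are preserved by conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By (M2) and Theorem \ref{thmB}, it suffices to show that if $\partial_\sigma\Gamma$ carries an invariant probability measure, then it carries a tame one.

\emph{Case} (a). By Theorem \ref{linear}, every invariant measure on $\partial_\sigma\Gamma$ is supported on $\partial\cI(\Gamma)\cap\partial_\sigma\Gamma$, and $\Gamma$ acts on this set through an amenable quotient. If the set is nonempty, it therefore has an invariant mean, which gives a tame measure. It is empty exactly when $\bs$ is proper on $\cI(\Gamma)$. This proves both assertions in case (a).

In case (b), let $H$ be the closure of $\bs(\Gamma)$. Let $m$ be the mean on $\Gamma$ defined by an invariant measure on $\partial_\sigma\Gamma$. Fix $k$ larger than the order of every finite subgroup of $\Gamma$, so that any $k$ distinct elements generate an infinite group.

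\emph{Case} (b), \emph{$H$ non-archimedean.} The iterated integral $m^{\otimes k}$ is an invariant mean on $\Gamma^k$. For every open subgroup $V<H$, it gives mass $1$ to the tuples of distinct elements of $\bs^{-1}(V)$. Such a tuple $\mathbf g$ lies in $X_k$, and $\kappa(\mathbf g)\in\partial(\bs^{-1}(V))$. Hence the mean $\kappa_*m^{\otimes k}$ defines a tame measure on $\partial_\sigma\Gamma$.

\emph{Case} (b), \emph{$H$ locally compact.} We use the structure theory of locally compact groups \cite{MZ55}. The identity component $H^0$ has a largest compact normal subgroup $C$. It is normal in $H$, and the identity component $R=H^0/C$ of $H/C$ is a Lie group. By the Gleason--Yamabe theorem, an open subgroup of $H/C$ has arbitrarily small compact normal subgroups $L$ with Lie quotient. Take $L$ so small that $L\cap R=1$. Then $L$ is profinite and $R\times L$ is an open subgroup of $H/C$.

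Let $\mathfrak r$ be the Lie algebra of $R$, on which $\Gamma$ acts by the adjoint representation. When $\bs(g)$ is close to $1$, write its image in $H/C$ as $\exp(p(g))\,l(g)$, with $p(g)\in\mathfrak r$ small and $l(g)\in L$. Put $p(g)=0$ for the other $g\in\Gamma$. Since $R$ has no small subgroups, each $h\in\Gamma$ conjugates some open subgroup of $L$ into $L$. Therefore, for each $h\in\Gamma$,
\begin{equation}\label{equiv}
p(hgh^{-1})=\Ad(h)p(g)\quad\text{for $m$-almost every }g.
\end{equation}
Let $A\subset\mathfrak r$ be a countable invariant additive subgroup containing $p(\Gamma)$. By \eqref{equiv}, $p_*m$ is a conjugation invariant mean on the linear group $A\rtimes\Ad(\Gamma)$. Theorem \ref{linear} now gives a normal subgroup $\Gamma_0\lhd\Gamma$ with amenable quotient such that, for each $h\in\Gamma_0$,
\begin{equation}\label{fixed}
p(hgh^{-1})=p(g)\quad\text{for $m$-almost every }g.
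\end{equation}

Suppose that some $x\in\partial_\sigma\Gamma$ has a finite $\Gamma_0$-orbit. Then $\Gamma\cdot x$ has a finite-to-one equivariant map onto a $\Gamma/\Gamma_0$-set. So it has an invariant mean, and we are done.

Suppose now that all $\Gamma_0$-orbits in $\partial_\sigma\Gamma$ are infinite. For finite $T\subset\Gamma_0$, the set $\{x\in\beta\Gamma\mid|T\cdot x|\geq n\}$ is open. By compactness, for each $n$ it contains $\partial_\sigma\Gamma$ for some $T=T_n$. Then $m$-almost every $g$ has at least $n$ distinct conjugates under $T_n$.

By the Day--Namioka argument, there is a net of nonempty finite sets $F\subset\Gamma$, eventually contained in each $m$-conull set, such that $|hFh^{-1}\triangle F|/|F|\to0$ for all $h$. Let $\nu_F$ be the law of $(g_1,\dots,g_k)$, where $g_1$ is uniform in $F$ and the other entries are then chosen independently and uniformly in $F\cap p^{-1}(p(g_1))$. If $|F|=|F'|$, then
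\[
\|\nu_F-\nu_{F'}\|_1\leq2k\,|F\triangle F'|/|F| .
\]
Indeed, if a fiber of $p$ meets $F\cup F'$ in $b>0$ points and $F\cap F'$ in $c$ points, then over this fiber the two measures have common mass at least $c^kb^{1-k}/|F|\geq(b-k(b-c))/|F|$. Summing over the fibers gives the bound.

By \eqref{equiv}, we eventually have $h\cdot\nu_F=\nu_{hFh^{-1}}$. So any accumulation point $\nu$ of $(\nu_F)$ is an invariant mean on $\Gamma^k$. By \eqref{fixed} and the choice of $T_n$, the proportion of $g\in F$ whose fiber in $F$ has at least $n$ points tends to $1$, for every $n$. Thus $\nu$-almost every tuple $\mathbf g$ has distinct entries, and the images in $H/C$ of the elements $g_1^{-1}g_j$, $1\leq j\leq k$, lie in $L$. These $k$ elements generate an infinite subgroup with relatively compact image in $H$. So $\bs$ is not proper on $\langle\mathbf g\rangle$. By Lemma \ref{tuples}, $\kappa_*\nu$ is an invariant mean on the set $\partial_\sigma\Gamma$, and it gives a tame measure.
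\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Apply Theorem \ref{thmC}(b) with $M=\C$, so that $\partial_\sigma\Gamma=\partial\Gamma$. Since $\Gamma$ is ICC, a conjugation invariant mean on $\Gamma\setminus\{1\}$ vanishes on finite sets. It is thus the same thing as an invariant probability measure on $\partial\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{thmE}}

Like the example of \cite{Va09}, our construction uses a property (T) group acting through its congruence quotients. The two actions will differ by a twist built from the following characters. A finite group $I$ acts on $\Z^I$ by left translation.

\begin{lem}\label{random}
Let $n\geq1$. For every sufficiently large finite group $I$, there is a character $\chi$ of $\Z^I$ such that
\[
\Big|\frac1{|I|}\sum_{h\in I}\chi(h\cdot a)\Big|\leq\frac12\quad\text{for all }a\in\Z^I\text{ with }0<\|a\|_1\leq n .
\]
\end{lem}
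\begin{proof}
Put $d=|I|$ and choose $\chi\in\T^I$ according to the Haar measure. For fixed $a$, the average above has expectation $0$. Each point of $I$ lies in the support of $h\cdot a$ for at most $n$ values of $h$. So changing one coordinate of $\chi$ changes the average by at most $2n/d$. Apply the bounded differences inequality \cite{McD89} to its real and imaginary parts: its modulus exceeds $1/2$ with probability at most $4\exp(-d/(32n^2))$. There are at most $(2d+1)^n$ choices of $a$, so a suitable $\chi$ exists when $d$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
\emph{The group.} Let $\Lambda$ be the kernel of $\SL_3(\Z)\to\SL_3(\Z/3\Z)$. It is torsion-free and has property (T). Choose primes $3<p_1<p_2<\cdots$ so large that Lemma \ref{random} applies to $n$ and $I_n=\SL_3(\Z/p_n\Z)$, and let $\chi_n$ be the resulting character. The group $\Lambda$ surjects onto $I_1\times\dots\times I_n$ for each $n$. Put
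\[
A=\bigoplus_{n\geq1}\Z^{I_n},\qquad\chi(a)=\prod_n\chi_n(a_n),\qquad\ell(a)=\sum_n\frac{\|a_n\|_1}{n},
\]
and $Z=\{a\in A\mid\ell(a)\leq1\}$. The average of $\chi$ over the $\Lambda$-orbit of $a$ is the product of the averages of $\chi_n$ over $I_n\cdot a_n$. For $a\in Z\setminus\{0\}$, it therefore has modulus at most $1/2$. Since $|\chi-1|^2=2-2\operatorname{Re}\chi$, we get
\begin{equation}\label{orbit}
\sum_{a\in O}|\chi(a)-1|^2\geq|O|\quad\text{for every $\Lambda$-orbit }O\subset Z\setminus\{0\}.
\end{equation}
Let $G=\Lambda*\langle t\rangle$, where $t$ has infinite order and acts trivially on $A$. The group $\Gamma=A\rtimes G$ is countable and torsion-free.

\emph{The factor and the actions.} Define $f:\Gamma\to[0,1]$ by $f=e^{-\ell}$ on $A$ and $f=0$ outside $A$. This function is positive definite and conjugation invariant. Let $\sigma:\Gamma\curvearrowright B$ be the free Bogoljubov action \cite{VDN92} associated with its real GNS representation. The algebra $B$ is generated by the translates of a semicircular element $s$ with $\tau(\sigma_g(s)s)=f(g)$. Hence
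\begin{equation}\label{semicircular}
\|\sigma_g(\sigma_h(s))-\sigma_h(s)\|_2^2=2-2f(g)\quad\text{for all }g,h\in\Gamma .
\end{equation}

Next, let $G$ act on $L(A)=\{v_a\mid a\in A\}''$ in such a way that $h\in\Lambda$ sends $v_a$ to $v_{h\cdot a}$, and $t$ sends $v_a$ to $\overline{\chi(a)}v_a$. Let $D$ be the tracial crossed product, with canonical unitaries $(v_h)_{h\in G}$. Then $v_{ah}=v_av_h$ defines a projective representation of $\Gamma$ in $D$.

Put $M=B*D*L(\F_2)$, and extend $\sigma$ by the identity on the last two free factors. As an $L(\F_2)$-bimodule, $\rL^2(M)\ominus\rL^2(L(\F_2))$ is a multiple of the coarse bimodule. Moreover, $\F_2$ is not inner amenable. So, if $b_1,b_2$ are its generators, there is $C>0$ such that
\begin{equation}\label{gap}
\|c-\tau(c)\|_2^2\leq C\big(\|[c,b_1]\|_2^2+\|[c,b_2]\|_2^2\big)\quad\text{for all }c\in M.
\end{equation}
Thus $M$ is a full $\II_1$ factor. If $\sigma_g=\Ad(c)$, then $c$ is a scalar by \eqref{gap}, and $g=1$ by \eqref{semicircular}. So $\sigma$ is outer. Since $\sigma$ fixes $D$ pointwise, $\sigma'_g=\Ad(v_g)\circ\sigma_g$ is also an action. It induces the same homomorphism to $\Out(M)$.

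\emph{The factor $M\rtimes_\sigma\Gamma$ is not full.} Let $(e_i)_{i\in I_n}$ be the basis of $\Z^{I_n}$, and put
\[
x_n=|I_n|^{-1/2}\sum_{i\in I_n}(u_{e_i}+u_{e_i}^*).
\]
This element commutes with every $u_g$. By \eqref{semicircular}, $\sigma_g\to\id$ as $f(g)\to1$. Since $f(\pm e_i)=e^{-1/n}$, we get for every $c\in M$
\[
\|[c,\exp(\mathrm ix_n)]\|_2^2\leq\|[c,x_n]\|_2^2=\frac1{|I_n|}\sum_{i\in I_n,\,\pm}\|\sigma_{\pm e_i}(c)-c\|_2^2\to0 .
\]
So the unitaries $\exp(\mathrm ix_n)$ form a central sequence. Their traces tend to $e^{-1}$ by the central limit theorem, so this sequence is not trivial.

\emph{The factor $M\rtimes_{\sigma'}\Gamma$ is full.} In this crossed product, put $w_g=v_g^*u_g$. It implements $\sigma_g$ on $M$, so it commutes with $D$ and with $L(\F_2)$. Substituting $u_g=v_gw_g$ in the relations of $\Gamma$ gives
\begin{equation}\label{twist}
w_hw_aw_h^*=w_{h\cdot a},\qquad w_tw_aw_t^*=\chi(a)w_a\qquad(a\in A,\ h\in\Lambda).
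\end{equation}
Let $y_n=\sum_gy_{n,g}w_g$ be a bounded central sequence, with $y_{n,g}\in M$. We modify it three times by vectors whose $\rL^2$-norms tend to $0$. First, applying \eqref{gap} to each $y_{n,g}$, we may replace $y_n$ by $\sum_g\zeta_n(g)w_g$ with $\zeta_n\in\ell^2(\Gamma)$. Second, asymptotic commutation with $s$ gives $\sum_g|\zeta_n(g)|^2(1-f(g))\to0$. Since $f\leq e^{-1}$ outside $Z$, we may assume that $\zeta_n\in\ell^2(Z)$. Third, the vectors $\zeta_n$ are almost $\Lambda$-invariant by \eqref{twist}, so by property (T) we may assume that they are $\Lambda$-invariant. Now \eqref{orbit} and asymptotic commutation with $w_t$ give
\[
\sum_{a\in Z\setminus\{0\}}|\zeta_n(a)|^2\leq\sum_{a\in Z}|\zeta_n(a)|^2\,|\chi(a)-1|^2\to0 .
\]
Hence $\|y_n-\tau(y_n)\|_2\to0$, and $M\rtimes_{\sigma'}\Gamma$ is full.
\end{proof}

\end{document}
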